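\documentclass[12pt, letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dom}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dom}{Dom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Strichartz and spectral cluster estimates on polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a polyhedron of any dimension, convex or not, waves obey the Euclidean Strichartz estimates and spectral clusters obey Sogge's bounds, with no loss. Both results follow from a theorem that transfers space-time estimates from $\R^n$ to cones with polyhedral links. The theorem also gives global Strichartz estimates for $N$ particles with repulsive inverse square interactions. As an application, the defocusing energy critical wave equation is globally well posed on every three-dimensional polyhedron.
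\end{abstract}

\maketitle

\section{Introduction}

By a \emph{polyhedron} $\Omega\subset\R^n$, $n\ge2$, we mean the interior of a finite union of closed $n$-simplices. It need not be convex or Lipschitz. Near each boundary point it coincides with a product cone
\[
(0,\infty)_r\times Y,\qquad dr^2+r^2g_Y,
\]
whose link $Y$ is a spherical polyhedron and so has corners of its own. We consider the equation $(\partial_t^2+H)u=0$, where $H$ is the nonnegative Laplacian with either the Dirichlet or the Neumann condition on each face.

We call $(q,p)$, with $2\le q\le\infty$ and $2\le p<\infty$, a \emph{wave pair} if $\frac2q+\frac{n-1}p\le\frac{n-1}2$, and a \emph{Schr\"odinger pair} if $\frac2q+\frac np=\frac n2$. The endpoint $q=2$ is allowed. We set
\[
s=\frac n2-\frac np-\frac1q,\qquad
\delta(p)=\max\Big\{\frac{n-1}2\Big(\frac12-\frac1p\Big),\ n\Big(\frac12-\frac1p\Big)-\frac12\Big\}.
\]
Our main result is the following.

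\begin{theorem}\label{thm:main}
On every polyhedron $\Omega$ we have
\begin{align}
\norm{e^{it\sqrt H}f}_{L^q([0,1];L^p)}&\lesssim\norm{(1+H)^{s/2}f}_{L^2}&&\text{for wave pairs},\label{eq:wave}\\
\norm{\one_{[\lambda,\lambda+1]}(\sqrt H)f}_{L^p}&\lesssim\lambda^{\delta(p)}\norm f_{L^2}&&\text{for }\lambda\ge1,\ 2\le p\le\infty,\label{eq:cluster}\\
\norm{e^{itH}f}_{L^q([0,1];L^p)}&\lesssim\norm{(1+H)^{1/(2q)}f}_{L^2}&&\text{for Schr\"odinger pairs}.\label{eq:schr}
\end{align}
The same is true on every compact polyhedral space in the sense of Section~\ref{sec:geometry}.
\end{theorem}

Thus diffraction by edges and vertices costs nothing in $L^p$. Estimates \eqref{eq:cluster} and \eqref{eq:schr} are those proved on closed manifolds by Sogge~\cite{Sogge} and by Burq--G\'erard--Tzvetkov~\cite{BGT}. The exponents in \eqref{eq:wave} and \eqref{eq:cluster} are optimal, because the Euclidean examples fit in a ball inside $\Omega$. For some exponents both estimates are false on smooth strictly convex domains~\cite{Ivanovici,SmithSogge}.

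Theorem~\ref{thm:main} is the local form of a global statement about cones.

\begin{theorem}\label{thm:cone}
On every polyhedral cone of dimension $n\ge2$, estimate \eqref{eq:cluster} holds, and
\[
\norm{e^{it\sqrt H}f}_{L^q(\R;L^p)}\lesssim\norm{H^{s/2}f}_{L^2},\qquad
\norm{e^{itH}f}_{L^q(\R;L^p)}\lesssim\norm f_{L^2}
\]
for wave pairs and Schr\"odinger pairs, respectively.
\end{theorem}

Both theorems come from one transference result, stated below as Theorem~\ref{thm:transfer}. Our polyhedral spaces include piecewise flat manifolds, cracks, branching, and Aharonov--Bohm fluxes. They may also carry inverse square potentials that are singular on subspaces. The next statement is therefore a special case of Theorem~\ref{thm:cone}.

\begin{corollary}\label{cor:nbody}
Let $d\ge1$, $N\ge2$, $m_i>0$ and $a_{ij}\ge0$. The estimates of Theorem~\ref{thm:cone} hold on $\R^{dN}$ for the form sum
\[
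H=\sum_{i=1}^N\frac1{m_i}\Delta_{x_i}+\sum_{i<j}\frac{a_{ij}}{\abs{x_i-x_j}^2},\qquad x_i\in\R^d.
\]
\end{corollary}

We also obtain for polyhedra the result that Burq--Lebeau--Planchon~\cite{BLP} proved for smooth domains. Here $\dom$ is the form domain of $H$.

\begin{theorem}\label{thm:nlw}
Let $\Omega\subset\R^3$ be a polyhedron. For all initial data in $\dom\times L^2$, the equation $\partial_t^2u+Hu+\abs u^4u=0$ has a unique solution in $C(\R;\dom)\cap C^1(\R;L^2)\cap L^5_{\mathrm{loc}}(\R;L^{10})$.
\end{theorem}

The study of waves on product cones goes back to Cheeger--Taylor~\cite{CT}. For smooth links, Baskin--Marzuola~\cite{BM} found the complete long-time expansion of a solution with smooth, compactly supported data, and of its radiation field. Nonlinear and spectral problems call for bounds that are uniform over all data in a Sobolev space. Strichartz estimates of this kind are due to Ford~\cite{Ford} and Blair--Ford--Marzuola~\cite{BFM1} on flat two-dimensional cones, and to Zhang--Zheng~\cite{ZZ} on cones with a smooth closed link. Pointwise decay on such cones is sensitive to focusing; see Jia--Zhang~\cite{JZ}.

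The closest earlier results concern polygons. For $n=2$, with Dirichlet or with Neumann conditions, Theorem~\ref{thm:main} is contained in the work of Blair--Ford--Marzuola~\cite{BFM1,BFM2} and Blair--Ford--Herr--Marzuola~\cite{BFHM}. Baskin--Marzuola--Wunsch~\cite{BMW} treated the exterior problem. These proofs rest on explicit kernels for the cone over a circle. At a general vertex in dimension three no such kernel is available. What is known there concerns the propagation of singularities, by Vasy~\cite{Vasy} and Melrose--Vasy--Wunsch~\cite{MVW}. To our knowledge, Theorems~\ref{thm:main} and~\ref{thm:cone} are new for general polyhedra and polyhedral cones in every dimension $n\ge3$. In the direction of Corollary~\ref{cor:nbody}, Burq--Planchon--Stalker--Tahvildar-Zadeh~\cite{BPST} treated a single inverse square potential and Hong~\cite{Hong} treated small $N$-body interactions.

We construct no parametrix and prove no pointwise kernel bound for the wave group. The argument uses the flatness of the faces, and its constants depend on the polyhedron.

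\subsection{A sketch of the proof of Theorem~\ref{thm:main}}

Near a face of codimension $m$, a polyhedron is a product $\R^{n-m}\times C$, where $C$ is an $m$-dimensional cone. Near any ray, $C$ is in turn a product $\R_{x_1}\times C'$. A partition of unity on the link of $C$ therefore moves a solution to spaces with $m$ replaced by $m-1$, at the cost of a source term. We argue by induction on $m$. The difficulty is that the source term is scale invariant: estimating each dyadic shell about the face separately loses a logarithm.

We localize the solution to frequency $\eta$ in $C$ and angular frequency $L$. Both quantities are conserved, and the pieces are square summable. Such a piece is exponentially small in $r\ll L/\eta$. In the shell $r\sim2^lL/\eta$ it travels at an angle $O(2^{-l})$ to the radial direction, and this has two consequences. First, the source term is integrable in $x_1$. The part of the wave that crosses the hyperplanes $x_1=\text{const}$ is then a superposition of exact solutions restricted to half-spaces. Second, the part that moves almost parallel to these hyperplanes has relative size $2^{-l}$, so it can be estimated one shell at a time. Both parts are controlled by the \emph{homogeneous} estimate on the simpler space. This closes the induction and preserves the endpoints.

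Several ingredients are borrowed. Partitions of unity of degree zero, with an induction over subspaces, are standard in $N$-body scattering. Gluing Strichartz estimates by local smoothing is due to Staffilani--Tataru~\cite{ST}, and the gain from angular frequency appears in Sugimoto~\cite{Sugimoto}. The decomposition in $\eta$ resembles that of Smith--Sogge~\cite{SmithSogge}. The two lemmas of Section~\ref{sec:spaces} are versions of the $X^{s,b}$ transference principle (see~\cite{Tao}) and of an argument of Ionescu--Kenig~\cite{IK}.

Section~\ref{sec:geometry} describes the spaces and Section~\ref{sec:calculus} their functional calculus. Section~\ref{sec:spaces} introduces the space-time norms. The inductive step is in Section~\ref{sec:step}, and the theorems are proved in Sections~\ref{sec:proof} and~\ref{sec:nlw}.

\subsection{Notation}

We write $D=-i\partial$, and all Laplacians are nonnegative. A norm without a subscript is an $L^2$ norm. We fix a smooth $\varphi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\beta(\sigma)=\varphi(\sigma)-\varphi(2\sigma)$. Thus $\beta$ is supported in $[1/2,2]$ and its dyadic dilates sum to $1$ on $(0,\infty)$.

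\section{Polyhedral geometry}\label{sec:geometry}

A \emph{compact polyhedral space} of dimension $n$ is a finite simplicial complex that is the union of its $n$-simplices, with Euclidean metrics on these that agree on common faces. A \emph{polyhedral cone} is defined in the same way from finitely many $n$-dimensional simplicial cones with a common vertex. We call the top-dimensional pieces \emph{cells}. Each space comes with two further pieces of data.
\begin{enumerate}
\item On each face of codimension one we impose a set, possibly empty, of conditions of the form $u_i=0$ or $u_i=e^{i\vartheta}u_j$. Here the $u_i$ are the traces from the adjacent cells and the $\vartheta$ are real constants.
\item On each cell we fix a finite sum $V=\sum a_i\dist(\cdot,A_i)^{-2}$. Here $a_i\ge0$, and the $A_i$ are proper affine subspaces of the span of the cell. On a cone they are linear subspaces.
\end{enumerate}
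The space $\dom$ consists of the functions that are $H^1$ on each cell, satisfy the conditions, and have $V^{1/2}u\in L^2$. We let $H$ be the self-adjoint operator of the closed form $\int\abs{\nabla u}^2+V\abs u^2$ on $\dom$.

For a triangulated polyhedron we take $V=0$ and impose $u_i=u_j$ on interior faces, $u_i=0$ on Dirichlet faces, and nothing on Neumann faces. Faces of codimension two have capacity zero, so this gives the usual Laplacian. More generally, we may subdivide cells and impose continuity on the new faces without changing $H$. In particular, if $C$ is a polyhedral cone then so is $\R^k\times C$, and its operator is $\Delta_{\R^k}+H_C$. After a rescaling of the variables, the operator of Corollary~\ref{cor:nbody} is of this type on $\R^{dN}$ divided into orthants.

On a cone $C$ we write $r$ for the distance to the vertex. The \emph{link} $Y=\{r=1\}$ is a complex of spherical simplices. It inherits the conditions and the potential, and hence an operator $H_Y\ge0$ with compact resolvent.

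\subsection{Tangent cones}

Let $M$ be a compact polyhedral space or a link, and let $z\in M$. The tangent cones at $z$ of the cells containing $z$ form, after subdivision, a polyhedral cone $C_z$. We give it the conditions of the faces through $z$, and those terms of $V$ for which $z\in A_i$. In each cell containing $z$ take the ball of radius $\delta_z$ about $z$, and let $U_z$ be the union of these balls. We choose $\delta_z\le\pi/3$ so small that the closed balls meet only those faces and subspaces $A_i$ that contain $z$.

If $M$ is a compact polyhedral space, then $U_z$ is identified with a ball in $C_z$, and the two potentials differ by a bounded function. If $M=Y$ is the link of $C$, then the cone over $U_z$ is identified with
\[
\{(x_1,x')\in\R\times C_z:\ \abs{x'}<x_1\tan\delta_z\}.
\]
In this region, with $\theta$ the angle to $z$,
\begin{equation}\label{eq:chart}
x_1=r\cos\theta,\qquad\cos\theta\ge\tfrac12,\qquad D_{x_1}=\cos\theta\,D_r-r^{-1}\sin\theta\,D_\theta .
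\end{equation}
The potential of $C$ exceeds that of $\R\times C_z$ there by a function $V'=O(r^{-2})$.

These identifications respect the metrics and the conditions. Suppose a function in the domain of one operator is compactly supported in such a chart. Then its extension by zero lies in the domain of the other operator, and the two operators differ on it only by the difference of the potentials. To see this, multiply test functions by a Lipschitz cutoff equal to $1$ near the support.

\begin{lemma}\label{lem:partition}
There are finitely many points $z_\alpha\in M$ and a partition of unity $\chi_\alpha$, with $\chi_\alpha$ compactly supported in $U_{z_\alpha}$ and smooth on each closed cell, such that $\chi_\alpha$ preserves $\Dom H$ and
\[
[H,\chi_\alpha]g=-2\nabla\chi_\alpha\cdot\nabla g+(\Delta\chi_\alpha)g.
\]
\end{lemma}

\begin{proof}
Consider the continuous real functions that are smooth on each closed cell and have zero normal derivative on each of its faces. This class is closed under sums and under quotients with nonvanishing denominator. It contains every bump function of the distance to $z$ that is constant near $z$ and supported in $U_z$, because the faces meeting $U_z$ are totally geodesic and pass through $z$. By compactness it contains a partition of unity of the required kind.

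If $\chi$ is in this class and $g,g'\in\dom$, integration by parts on each cell produces no boundary term. It gives
\[
\int\nabla(\chi g)\cdot\nabla\bar g'=\int\nabla g\cdot\nabla(\chi\bar g')+\int\big((\Delta\chi)g-2\nabla\chi\cdot\nabla g\big)\bar g'.
\]
Since $\chi g'\in\dom$, the lemma follows.
\end{proof}

\section{The functional calculus of $H$}\label{sec:calculus}

\subsection{Littlewood--Paley theory}

\begin{lemma}\label{lem:lp}
Let $M$ be a polyhedral cone, a compact polyhedral space or a link, of dimension $d\ge1$.
\begin{enumerate}
\item For $1\le p_1\le p_2\le\infty$ we have $\norm{e^{-tH}}_{L^{p_1}\to L^{p_2}}\lesssim t^{-\frac d2(\frac1{p_1}-\frac1{p_2})}$. Here $t>0$, and $t\le1$ if $M$ is compact.
\item If $\abs{\sigma^jF^{(j)}(\sigma)}\le1$ for $0\le j\le d+1$, then $\norm{F(H)}_{L^p\to L^p}\lesssim1$ for $1<p<\infty$.
\item Put $A=\sqrt H$ on a cone and $A=\sqrt{1+H}$ otherwise. For $2\le p<\infty$ and $g\in L^2$,
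\[
\norm g_{L^p}^2\lesssim\sum_{\lambda\text{ dyadic}}\norm{\beta(A/\lambda)g}_{L^p}^2.
\]
\end{enumerate}
Parts (2) and (3) also hold for functions with values in a Hilbert space.
\end{lemma}

\begin{proof}
The map $u\mapsto u/\max(1,\abs u)$ preserves $\dom$ and does not increase the form. Hence $e^{-tH}$ is a contraction on every $L^p$~\cite[Chapter 2]{Ouhabaz}. The Nash inequality holds for $H^1$ functions on each cell. It is homogeneous on a simplicial cone, which is a linear image of an orthant. There are finitely many cells, so the inequality holds on $\dom$, and Nash's argument gives (1).

We give $M$ its length metric, treating components separately. Balls of radius $R$ less than the diameter have volume comparable to $R^d$. Bounded Lipschitz functions multiply $\dom$ into itself, which gives the Davies--Gaffney estimate and finite speed of propagation. The Davies--Gaffney estimate and (1) imply a Gaussian upper bound for the heat kernel~\cite{CS}. On a doubling space such a bound implies (2)~\cite[Theorem 3.1]{DOS}.

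A bounded operator on $L^p$ extends boundedly to Hilbert-valued functions. By (2), Khintchine's inequality and duality, we get $\norm g_{L^p}\lesssim\norm{(\sum\abs{\beta(A/\lambda)g}^2)^{1/2}}_{L^p}$. Here we use that $H$ has no kernel on a cone. Minkowski's inequality gives (3).
\end{proof}

\subsection{Separation of variables}\label{sec:separation}

Let $C$ be a polyhedral cone of dimension $m\ge2$. We also allow a single half-line with potential $a/r^2$, $a>0$. In that case $m=1$, both $Y$ and its tangent cone are points, and $H_Y=a$.

Let $e_j$ be an orthonormal basis of $L^2(Y)$ with $H_Ye_j=\mu_j^2e_j$, and set
\[
\gamma=\frac{m-2}2,\qquad\nu_j=(\mu_j^2+\gamma^2)^{1/2},\qquad\Lambda=(1+H_Y)^{1/2}.
\]
The form of $H_C$ is the direct sum of its restrictions to the modes $g(r)e_j$. On each mode $C_c^\infty(0,\infty)$ is a core, because $m\ge2$ or $\mu_j\ne0$. Thus
\[
H_C=D_r^2-\frac{m-1}r\partial_r+\frac1{r^2}H_Y
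\]
is the Friedrichs extension on each mode. As in~\cite{CT}, it is diagonalized by Hankel transforms. The generalized eigenfunctions are $r^{-\gamma}J_{\nu_j}(\kappa r)e_j$, with eigenvalue $\kappa^2$ and Plancherel measure $\kappa\,d\kappa$.

Besides the power series and the recurrence $J_\nu'(\sigma)=\nu\sigma^{-1}J_\nu(\sigma)-J_{\nu+1}(\sigma)$, we need only one fact about Bessel functions:
\begin{equation}\label{eq:bessel}
\int_0^RJ_\nu(\sigma)^2\,\sigma\,d\sigma\le R\qquad(\nu\ge0,\ R>0).
\end{equation}
For $R\le2\nu$ this follows from $\int_0^\infty J_\nu^2\,d\sigma/\sigma=1/(2\nu)$. For $\sigma>2\nu$ the integrand is less than $1$, since $J_\nu(\sigma)^2\le\frac2\pi(\sigma^2-\nu^2)^{-1/2}$. See~\cite[\S\S13.42, 13.74]{Watson}.

\section{Function spaces}\label{sec:spaces}

We fix a smooth real function $\omega$ on $(0,\infty)$ with $\omega'>0$. We also fix one of the space-time norms
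\[
\cN=L^q_tL^p_x\quad\text{or}\quad\cN=L^p_xL^2_t,\qquad2\le q\le\infty,\quad2\le p<\infty.
\]

\begin{definition}
A polyhedral cone $X$ has \emph{property (E)} if, for every compact interval $I\subset(0,\infty)$,
\[
\norm{e^{it\omega(\sqrt H)}f}_{\cN(\R\times X)}\le C_I\norm f\qquad\text{whenever }f=\one_I(\sqrt H)f.
\]
\end{definition}

From now on constants may depend on $I$. Let $\cT(X)$ be the space of functions in $L^2(\R\times X)$ whose Fourier transform in $t$ is supported in $\omega(I)$. Define $\zeta$ by $\zeta(\omega(\lambda))=\lambda^2$, and consider the self-adjoint operator
\[
P=H-\zeta(D_t)\qquad\text{on }\cT(X).
\]

Spatial cutoffs preserve $\cT(X)$ but destroy the localization in $H$. For this reason we estimate cut off solutions in the sum space $\cN+L^2$ and restore the localization at the end. For $\psi\in C_c^\infty(\R)$, Lemma~\ref{lem:lp} and the inequalities of Young and Minkowski give
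\begin{equation}\label{eq:restore}
\norm{\psi(D_t)\psi(H)w}_{\cN}\lesssim\norm w_{\cN+L^2}.
\end{equation}
This holds on cones, and uniformly on the dilates by $\lambda\ge1$ of a compact polyhedral space.

The next two lemmas extend property (E) to approximate solutions.

\begin{lemma}\label{lem:quasi}
If $X$ has property (E), then $\norm w_{\cN+L^2}\lesssim\norm w^{1/2}\norm{Pw}^{1/2}$ for all $w\in\Dom P$.
\end{lemma}

\begin{proof}
Put $K_0=\frac12(\min I)^2$. The part $\one_{\abs P>K_0}w$ has $L^2$ norm at most $\min(\norm w,K_0^{-1}\norm{Pw})$, which is acceptable.

Suppose next that $w'=\one_{\abs P\le K}w'$ with $K\le K_0$. On the joint spectral support of $w'$, the operator $\sqrt H$ lies in a fixed compact subset of $(0,\infty)$, and $\abs{D_t-\omega(\sqrt H)}\lesssim K$. Therefore $g(t)=e^{-it\omega(\sqrt H)}w'(t)$ has Fourier transform supported in $\abs\sigma\lesssim K$, and
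\[
w'(t)=(2\pi)^{-1/2}\int e^{it\sigma}e^{it\omega(\sqrt H)}\hat g(\sigma)\,d\sigma.
\]
Property (E) and Cauchy--Schwarz give $\norm{w'}_\cN\lesssim K^{1/2}\norm{w'}$.

Put $K_1=\norm{Pw}/\norm w$. We apply the last bound to the part of $w$ with $\abs P\le\min(K_0,K_1)$, and to the dyadic parts with $K_1\le\abs P\le K_0$. The total is at most a constant times
\[
K_1^{1/2}\norm w+\sum_{K\ge K_1\text{ dyadic}}K^{-1/2}\norm{Pw}\lesssim\norm w^{1/2}\norm{Pw}^{1/2}.\qedhere
\]
\end{proof}

Now suppose that $X=\R_{x_1}\times X'$. We write
\[
P=D_{x_1}^2-B,\qquad B=\zeta(D_t)-H_{X'}.
\]
The operator $B$ is self-adjoint on $\cT(X')$ and bounded above.

\begin{lemma}\label{lem:lateral}
Suppose that $X=\R\times X'$ has property (E). If $w\in\Dom P$ is compactly supported in $x_1$, then for every $b>0$,
\[
\norm{\one_{B\ge b^2}\,w}_{\cN}\lesssim b^{-1/2}\norm{Pw}_{L^1_{x_1}L^2(\R\times X')}.
\]
\end{lemma}

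\begin{proof}
We first show that if $g\in\cT(X')$ and $g=\one_{B\ge b^2}g$, then
\begin{equation}\label{eq:trace}
\norm{e^{\pm ix_1\sqrt B}g}_\cN\lesssim\norm{B^{1/4}g}.
\end{equation}
Represent $H_{X'}$ as multiplication by a function $\mu\ge0$. The function on the left is then
\[
(2\pi)^{-1/2}\int e^{it\tau\pm ix_1\xi}\,\hat g(\tau)\,d\tau,\qquad\xi=(\zeta(\tau)-\mu)^{1/2}.
\]
We change variables from $\tau$ to $\xi$. Since $\tau=\omega(\sqrt{\xi^2+\mu})$, the integral equals $e^{it\omega(\sqrt H)}f$, where the Fourier transform of $f$ in $x_1$ is $\hat g\,d\tau/d\xi$ at $\pm\xi$. We have $f=\one_I(\sqrt H)f$ and $d\tau/d\xi=2\xi/\zeta'(\tau)\lesssim\xi$. Hence $\norm f\lesssim\norm{B^{1/4}g}$, and \eqref{eq:trace} follows from (E).

Put $F=\one_{B\ge b^2}Pw$. Solving the equation as an ordinary differential equation in $x_1$ gives
\[
\one_{B\ge b^2}\,w=-\int\one_{x_1>\sigma}\,\frac{\sin\big((x_1-\sigma)\sqrt B\big)}{\sqrt B}F(\sigma)\,d\sigma.
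\]
Multiplication by $\one_{x_1>\sigma}$ does not increase the norm of $\cN$. By \eqref{eq:trace} the integrand has norm $\lesssim\norm{B^{-1/4}F(\sigma)}\le b^{-1/2}\norm{F(\sigma)}$.
\end{proof}

\section{The inductive step}\label{sec:step}

The goal of this section is the following proposition.

\begin{proposition}\label{prop:step}
Let $C$ be as in Section~\ref{sec:separation}, and let $X=\R^k_y\times C$ with $k+m=n$. Suppose that $\R^n$ has property (E), and that $\R^{k+1}\times C_z$ has property (E) for every $z\in Y$. Then $X$ has property (E).
\end{proposition}

\subsection{Localization in frequency}

Let $u=e^{it\omega(\sqrt H)}f$ with $f=\one_I(\sqrt H)f$. The operators $H_C$, $\Lambda$ and $H$ commute. We apply Lemma~\ref{lem:lp}(3) on $C$ and then on $Y$, with the other variables frozen. Since $p,q\ge2$, Minkowski's inequality gives
\[
\norm u_\cN^2\lesssim\sum_{\eta,L\text{ dyadic}}\norm{\beta(\sqrt{H_C}/\eta)\beta(\Lambda/L)u}_\cN^2.
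\]
For $\cN=L^p_xL^2_t$ we use the Hilbert-valued version on bounded time intervals and then let the intervals grow. If $Y$ is a point, the sum in $L$ is finite and the second step is trivial.

The corresponding pieces of $f$ are almost orthogonal. It is therefore enough to prove $\norm u_\cN\lesssim1$ when $\norm f=1$ and $f$ is spectrally supported in
\[
\eta/2\le\sqrt{H_C}\le2\eta,\qquad L/2\le\Lambda\le2L.
\]
Here $\eta\lesssim1$ and $L\ge1$. \emph{All constants in this section are independent of $\eta$ and $L$.}

We expand $f$ by the Fourier transform in $y$ and the Hankel transform in $r$. We then replace the variable $\kappa$ by $\tau=\omega(\sqrt{\abs\xi^2+\kappa^2})$, so that $\kappa\,d\kappa=\frac12\zeta'(\tau)\,d\tau$. The Fourier transform of $u$ in $(t,y)$ becomes a finite sum
\begin{equation}\label{eq:rep}
\hat u=r^{-\gamma}\sum_jJ_{\nu_j}(\kappa r)\,a_j(\tau,\xi)\,e_j,\qquad\kappa=(\zeta(\tau)-\abs\xi^2)^{1/2},\qquad\sum_j\norm{a_j}^2\lesssim1.
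\end{equation}
The $a_j$ are supported in
\[
\Sigma=\{(\tau,\xi):\ \tau\in\omega(I),\ \eta/2\le\kappa\le2\eta\},
\]
and only indices with $L/2\le\nu_j+1\lesssim L$ occur. From here on $\kappa$ also denotes the corresponding Fourier multiplier in $(t,y)$. Thus $P=H_C-\kappa^2$ on the functions we consider.

Set $\rho_l=2^lL/(32\eta)$ for $l\ge0$, and $u_N=\varphi(r/\rho_N)u$. We will show that
\begin{equation}\label{eq:goal}
\norm{u_N}_{\cN+L^2}\lesssim1\qquad\text{uniformly in }N.
\end{equation}
This suffices. Indeed, choose $\psi$ with $\psi(D_t)\psi(H)u=u$. Then $\psi(D_t)\psi(H)u_N\to u$ boundedly in $L^2(X)$ for each $t$, and \eqref{eq:restore} and Fatou's lemma give $\norm u_\cN\lesssim1$.

With the partition of unity of Lemma~\ref{lem:partition} on $Y$, we have
\begin{equation}\label{eq:split}
u_N=u_0+\sum_\alpha\sum_{l=1}^N\chi_\alpha\,\beta(r/\rho_l)\,u.
\end{equation}

\subsection{Near the singular face}

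We estimate $u_0$ by comparison with $\R^n$.

\begin{lemma}\label{lem:core}
We have $\norm{u_0}_\cN\lesssim1$.
\end{lemma}

\begin{proof}
Let $h(t,y)\in L^2$ have Fourier support in $\Sigma$. Choose a Schwartz function $G$ on $\R^m$ with compact Fourier support and with $G\ge1$ on the unit ball. Put $w=G(\eta x)h(t,y)$, a function on $\R\times\R^k\times\R^m$. Then
\[
\norm w\lesssim\eta^{-m/2}\norm h,\qquad\norm{Pw}=\norm{(\Delta_x-\kappa^2)w}\lesssim\eta^{2-m/2}\norm h.
\]
The frequencies of $w$ are bounded. Lemma~\ref{lem:quasi} and \eqref{eq:restore} on $\R^n$ therefore give $\norm w_\cN\lesssim\eta^{-\gamma}\norm h$. The region $\{r\le2\rho_0\}\subset C$ has volume $\lesssim L^m\eta^{-m}$, so
\begin{equation}\label{eq:tube}
\norm{\one_{r\le2\rho_0}\,h}_{\cN(\R\times X)}\lesssim L^{m/p}\eta^{-\gamma}\norm h.
\end{equation}

We now insert the power series of $J_\nu$ in \eqref{eq:rep}. This gives
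\[
\abs u\le\eta^\gamma\sum_j\abs{e_j}\sum_{i\ge0}\frac{(\eta r)^{2i+\nu_j-\gamma}}{i!\,\Gamma(i+\nu_j+1)}\abs{h_{ij}(t,y)},\qquad\hat h_{ij}=\Big(\frac\kappa{2\eta}\Big)^{2i+\nu_j}a_j,
\]
and $\norm{h_{ij}}\lesssim1$. Fix $j$ and write $\nu=\nu_j$. On the support of $u_0$ we have $\eta r\le L/16\le\sigma$, where $\sigma=(\nu+1)/8$. Since $\nu\ge\gamma$ and $\Gamma(\nu+2)\ge((\nu+1)/e)^{\nu+1}$, the coefficients are bounded by constants with sum
\[
\sum_{i\ge0}\frac{\sigma^{2i+\nu-\gamma}}{i!\,\Gamma(i+\nu+1)}\le\frac{\sigma^{\nu-\gamma}e^{(\nu+1)/64}}{\Gamma(\nu+1)}\lesssim2^{-\nu}\lesssim2^{-L/2}.
\]
By Lemma~\ref{lem:lp}(1), the sum of $\sup\abs{e_j}$ over the indices that occur is bounded by a power of $L$. Thus \eqref{eq:tube} gives $\norm{u_0}_\cN\lesssim L^{O(1)}2^{-L/2}\lesssim1$.
\end{proof}

\subsection{Away from the singular face}

Fix $\alpha$ and write $\chi=\chi_\alpha$. Put
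\[
v_l=\chi\,\beta(r/\rho_l)u,\qquad v=\sum_{l=1}^Nv_l.
\]
We regard these as functions on $\R_t\times X_\alpha$, where $X_\alpha=\R_{x_1}\times(\R^k\times C_{z_\alpha})$. This cone has property (E). We write $P_\alpha=D_{x_1}^2-B$ for its operator $P$.

Let $T_l=\rho_l/\eta$. This is the time needed to cross the shell $S_l=\{\rho_l/2\le r\le2\rho_l\}$. We will repeatedly use
\begin{equation}\label{eq:scales}
1/\rho_l\le L/\rho_l\lesssim2^{-l}\eta.
\end{equation}
By Plancherel's theorem in $(t,y)$, \eqref{eq:rep} and \eqref{eq:bessel},
\begin{equation}\label{eq:shell}
\norm{\Lambda^i\partial_r^{i'}u}_{L^2(\R\times\R^k\times S_l)}\lesssim L^i\eta^{i'}T_l^{1/2},\qquad i=0,1,2,\quad i'=0,1.
\end{equation}
For $i'=1$ we have used the recurrence for $J_\nu'$, together with \eqref{eq:scales}.

Lemma~\ref{lem:partition} shows that $v_l\in\Dom P_\alpha$. Since $(H_C-\kappa^2)u=0$, we have $P_\alpha v_l=R_l+F_l$, where
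\[
R_l=\chi\,[H_C,\beta(r/\rho_l)]u,\qquad F_l=\beta(r/\rho_l)\big(r^{-2}[H_Y,\chi]-V'\chi\big)u.
\]
The commutator $[H_Y,\chi]$ is bounded relative to $\Lambda$, because $\norm{\nabla g}\le\norm{\Lambda g}$ on $Y$. Hence \eqref{eq:scales} and \eqref{eq:shell} give
\begin{equation}\label{eq:sources}
\norm{R_l}\lesssim\frac\eta{\rho_l}T_l^{1/2}=T_l^{-1/2},\qquad\norm{F_l}\lesssim\frac L{\rho_l^2}T_l^{1/2}\lesssim2^{-l}T_l^{-1/2}.
\end{equation}
We split $v$ with the spectral projections of $B$ at $b^2$, where $b=\eta/32$.

\begin{lemma}\label{lem:transversal}
We have $\norm{\one_{B\ge b^2}\,v}_\cN\lesssim1$.
\end{lemma}

\begin{proof}
The terms $R_l$ telescope:
\[
\sum_{l=1}^NR_l=\chi\,[H_C,\varphi(r/\rho_N)]u-\chi\,[H_C,\varphi(r/\rho_0)]u.
\]
The two terms on the right are supported in $S_N$ and $S_1$, and they obey the bounds \eqref{eq:sources} for $R_N$ and $R_1$. On $S_l$ we have $\abs{x_1}\le2\rho_l$, and $\rho_l^{1/2}T_l^{-1/2}=\eta^{1/2}$. By Cauchy--Schwarz in $x_1$,
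\[
\norm{P_\alpha v}_{L^1_{x_1}L^2}\lesssim\eta^{1/2}\Big(2+\sum_l2^{-l}\Big)\lesssim\eta^{1/2}.
\]
Now apply Lemma~\ref{lem:lateral}.
\end{proof}

The other part is small because $u$ is nearly radial in $S_l$.

\begin{lemma}\label{lem:tangential}
We have $\norm{\one_{B<b^2}\,v_l}\lesssim2^{-l}T_l^{1/2}$.
\end{lemma}

\begin{proof}
Let $\Theta=\varphi(16\abs{D_{x_1}}/\eta)$. It commutes with $B$. On the part of the joint spectrum where $B<b^2$ and $\Theta\ne1$, we have $\abs{D_{x_1}}\ge2b$ and hence $P_\alpha\ge3b^2$. So \eqref{eq:sources} and \eqref{eq:scales} give
\[
\norm{(1-\Theta)\one_{B<b^2}\,v_l}\lesssim\eta^{-2}T_l^{-1/2}=(\eta\rho_l)^{-1}T_l^{1/2}\lesssim2^{-l}T_l^{1/2}.
\]
It remains to prove the same bound for $\Theta v_l$.

Write $u=u^++u^-$ with $u^\pm=\frac12(u\pm\kappa^{-1}D_ru)$. The equation for $u$ gives
\[
(D_r\mp\kappa)u^\pm=\pm\frac1{2\kappa}(D_r^2-\kappa^2)u=\pm\frac1{2\kappa}\Big(\frac{m-1}r\partial_r-\frac1{r^2}H_Y\Big)u.
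\]
By \eqref{eq:scales} and \eqref{eq:shell}, this function has norm $\lesssim2^{-l}\eta T_l^{1/2}$ on the shell. So do $r^{-1}u^\pm$ and $r^{-1}\nabla_Yu^\pm$. Put $w^\pm=\chi\beta(r/\rho_l)u^\pm$, so that $v_l=w^++w^-$ and $\norm{w^\pm}\lesssim T_l^{1/2}$. From \eqref{eq:chart} we obtain
\begin{equation}\label{eq:radial}
\norm{(D_{x_1}\mp\kappa c)w^\pm}\lesssim2^{-l}\eta T_l^{1/2},\qquad c=\max\Big\{\frac12,\ \frac{x_1}{\max(r,\rho_l/2)}\Big\},
\end{equation}
because $c=\cos\theta$ on the support of $w^\pm$.

The function $c$ is defined on all of $X_\alpha$. It commutes with $\kappa$, and it is Lipschitz in $x_1$ with constant $O(1/\rho_l)$. The operator $\Theta$ is convolution in $x_1$ with a Schwartz kernel of width $1/\eta$. Schur's test gives $\norm{[c,\Theta]}\lesssim(\eta\rho_l)^{-1}\lesssim2^{-l}$. Therefore \eqref{eq:radial} also holds with $\Theta w^\pm$ in place of $w^\pm$.

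On the other hand, $\kappa c\ge\eta/4$, while $\abs{D_{x_1}}\le\eta/8$ on the range of $\Theta$. Thus
\[
\frac\eta8\norm{\Theta w^\pm}\le\norm{(D_{x_1}\mp\kappa c)\Theta w^\pm}\lesssim2^{-l}\eta T_l^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
The projection $\one_{B<b^2}$ commutes with $P_\alpha$. Lemmas~\ref{lem:quasi} and~\ref{lem:tangential} and the bounds \eqref{eq:sources} give
\[
\norm{\one_{B<b^2}\,v_l}_{\cN+L^2}\lesssim\big(2^{-l}T_l^{1/2}\cdot T_l^{-1/2}\big)^{1/2}=2^{-l/2}.
\]
We sum in $l$ and add Lemma~\ref{lem:transversal}. The result is $\norm v_{\cN+L^2}\lesssim1$ on $\R\times X_\alpha$. Restricting both summands to the chart gives the same bound on $\R\times X$. There are finitely many $\alpha$, so \eqref{eq:goal} follows from \eqref{eq:split} and Lemma~\ref{lem:core}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:cone}}\label{sec:proof}

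We deduce both theorems from the following more general one. We set $q=2$ when $\cN=L^p_xL^2_t$.

\begin{theorem}\label{thm:transfer}
Let $\omega$ and $\cN$ be as in Section~\ref{sec:spaces}, and suppose that $\R^n$ has property (E).
\begin{enumerate}
\item Every polyhedral cone of dimension $n$ has property (E).
\item Let $X$ be a compact polyhedral space of dimension $n$. If $\lambda$ is large and $f$ is spectrally supported in $\lambda/4\le\sqrt H\le4\lambda$, then
\begin{equation}\label{eq:local}
\norm{e^{it\lambda\omega(\sqrt H/\lambda)}f}_{\cN([0,1]\times X)}\lesssim\lambda^{\frac n2-\frac np-\frac1q}\norm f.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We show by induction on $m$ that $\R^{n-m}\times C$ has property (E) for every polyhedral cone $C$ of dimension $m$.

If $m=1$, then $C$ is a finite union of half-lines. On a half-line with nonzero potential, functions in $\dom$ vanish at the vertex. Such a half-line splits off as a direct summand, and Proposition~\ref{prop:step} applies to it because $\R^{k+1}\times C_z=\R^n$.

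On the remaining half-lines there is no potential, and the conditions say that the vector of traces lies in a fixed linear subspace. A constant unitary change of components turns them into Neumann and Dirichlet conditions, and changes the norm of $\cN$ by a bounded factor. Even and odd reflection then reduce the estimate to $\R^n$.

If $m\ge2$, the cones $C_z$ have dimension $m-1$, and Proposition~\ref{prop:step} completes the induction. The case $m=n$ is (1).

(2) Dilate $X$ by $\lambda$, and normalize $\norm f=1$ on the dilated space. Then $f$ is spectrally supported in $1/4\le\sqrt H\le4$. Choose a Schwartz function $\phi$ with $\phi\ge1$ on $[0,1]$ and with $\hat\phi$ compactly supported. Put
\[
w=\phi(t/\lambda)\,e^{it\omega(\sqrt H)}f.
\]
Take $I=[1/8,8]$. For large $\lambda$ the time frequencies of $w$ lie in $\omega(I)$, and $\abs{D_t-\omega(\sqrt H)}\lesssim1/\lambda$ on its joint spectral support. Thus
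\[
\norm w+\norm{\nabla w}\lesssim\lambda^{1/2},\qquad\norm{Pw}\lesssim\lambda^{-1/2}.
\]

Let $\chi_\alpha$ be the dilated partition of unity of Lemma~\ref{lem:partition}. Its first and second derivatives are $O(\lambda^{-1})$. We move $\chi_\alpha w$ to the tangent cone $C_{z_\alpha}$, which does not depend on $\lambda$. This changes the potential by $O(\lambda^{-2})$, so $\norm{P(\chi_\alpha w)}\lesssim\lambda^{-1/2}$ on that cone. Part (1) and Lemma~\ref{lem:quasi} give $\norm{\chi_\alpha w}_{\cN+L^2}\lesssim1$. Summing in $\alpha$ and applying \eqref{eq:restore}, we find $\norm w_\cN\lesssim1$. Undoing the dilation gives \eqref{eq:local}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:cone}]
Euclidean space has property (E) in the following cases:
\begin{enumerate}
\item $\omega(\lambda)=\lambda$ and $\cN=L^q_tL^p_x$, for wave pairs;
\item $\omega(\lambda)=\lambda^2$ and $\cN=L^q_tL^p_x$, for Schr\"odinger pairs;
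\item $\omega(\lambda)=\lambda$ and $\cN=L^p_xL^2_t$, for $p_c\le p<\infty$, where $p_c=2(n+1)/(n-1)$.
\end{enumerate}
The first two are the Strichartz estimates~\cite{KT}. The third follows from Plancherel's theorem in $t$, Minkowski's inequality, and the Stein--Tomas bound $\norm{\widehat{g\,d\sigma}}_{L^p(\R^n)}\lesssim\norm g_{L^2(\mathbb S^{n-1})}$ for $p\ge p_c$~\cite{Stein}.

On a cone, dilations conjugate $H$ to its multiples. Theorem~\ref{thm:transfer}(1) therefore gives the two Strichartz estimates of Theorem~\ref{thm:cone} on each dyadic frequency block, and Lemma~\ref{lem:lp}(3) sums the blocks. By the same scaling, \eqref{eq:local} holds on cones.

On a compact space, bounded frequencies are controlled by Lemma~\ref{lem:lp}(1). In the first case, \eqref{eq:local} and Lemma~\ref{lem:lp}(3) give \eqref{eq:wave}. In the second case, \eqref{eq:local} says that $\norm{e^{itH}f}_{L^q([0,1/\lambda];L^p)}\lesssim\norm f$. Adding $O(\lambda)$ such intervals costs a factor $\lambda^{1/q}$, and \eqref{eq:schr} follows.

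Finally let $f=\one_{[\lambda,\lambda+1]}(\sqrt H)f$ on either kind of space, with $\lambda$ large. The function $\int_0^1e^{it\sigma}dt$ is bounded away from zero for $\sigma\in[0,1]$. Hence
\[
f=\int_0^1e^{-it\lambda}e^{it\sqrt H}g\,dt
\]
for some $g$ in the same cluster with $\norm g\lesssim\norm f$. It follows that $\abs f\le\norm{e^{it\sqrt H}g}_{L^2_t[0,1]}$ pointwise. The third case of \eqref{eq:local} now gives \eqref{eq:cluster} for $p_c\le p<\infty$. Interpolation with $L^2$ gives the range $2\le p\le p_c$. For $p=\infty$, write $f=e^{-H/\lambda^2}f'$ with $f'$ in the same cluster and apply Lemma~\ref{lem:lp}(1) from $L^{p_c}$ to $L^\infty$. The same lemma covers bounded $\lambda$.
\end{proof}

\section{Proof of Theorem~\ref{thm:nlw}}\label{sec:nlw}

Once the Strichartz estimates are known, the argument is that of Grillakis~\cite{Grillakis} and Shatah--Struwe~\cite{SS}. We include it in order to show that the corners cause no difficulty.

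By \eqref{eq:wave} and Duhamel's formula, on time intervals of length at most one,
\begin{equation}\label{eq:inhom}
\norm u_{L^5L^{10}}+\norm u_{L^4L^{12}}\lesssim\norm{(u,\partial_tu)(t_1)}_{\dom\times L^2}+\norm{(\partial_t^2+H)u}_{L^1L^2}.
\end{equation}
A contraction argument in $L^5L^{10}$ gives local existence and uniqueness. The energy is conserved, and the solution continues past any time up to which $\abs u^4u\in L^1L^2$. Suppose that the solution exists for $t<0$ close to $0$. We have $\dom\subset L^6$ and
\begin{equation}\label{eq:holder}
\norm{\abs u^5}_{L^1L^2}\le\norm u_{L^\infty L^6}\norm u_{L^4L^{12}}^4.
\end{equation}
By compactness it is enough to show that each point of $\overline\Omega$ has a neighborhood on which $u\in L^4L^{12}$ up to $t=0$.

Use polar coordinates about such a point. For small $\delta\ge0$ and $t_1<0$, the region
\[
K_\delta=\{t_1<t<0,\ r<\delta-t\}
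\]
lies in the chart of the tangent cone. By finite speed of propagation, $u$ agrees on $K_\delta$ with the solution of the linear equation that has the same data at $t_1$ and source $-\one_{K_\delta}\abs u^4u$. So \eqref{eq:inhom}, \eqref{eq:holder} and a continuity argument give the following statement, where $\varepsilon>0$ depends only on $\Omega$ and on the bound for $u$ in $\dom\times L^2$:
\begin{equation}\label{eq:small}
\norm u_{L^\infty L^6(K_\delta)}\le\varepsilon\quad\Longrightarrow\quad\norm u_{L^4L^{12}(K_\delta)}<\infty.
\end{equation}

Put $U=ru$. With norms taken in $L^2(Y)$, define
\[
e=\tfrac12\big(\norm{U_t}^2+\norm{U_r}^2\big),\quad j=\operatorname{Re}\langle U_t,U_r\rangle,\quad W_1=\frac{\norm{\nabla_YU}^2}{2r^2},\quad W_2=\frac1{6r^4}\int_Y\abs U^6,
\]
and $W=W_1+W_2$. Then $\abs j\le e$, and the equation gives
\[
\partial_t(e+W)=\partial_rj,\qquad\partial_tj=\partial_r(e-W)-r^{-1}(2W_1+4W_2).
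\]
Set
\[
E_\delta(t)=\int_0^{\delta-t}(e+W)\,dr,\qquad G(t)=\int_0^{\abs t}\big(\abs t(e+W)+rj\big)\,dr\ge0.
\]
We integrate the identities over truncated cones. The lateral boundary terms are $-(e-j)-W$ for $E_\delta$ and $-2\abs tW$ for $G$, and both are nonpositive. The interior term for $G$ is $-2e-2W_1-4W_2$. In the integrated sense, therefore,
\begin{equation}\label{eq:monotone}
E_\delta'\le0,\qquad G'\le-2E_0.
\end{equation}

To justify \eqref{eq:monotone}, consider first the linear equation on the tangent cone, with a source in $L^1L^2$. By Hardy's inequality, the corresponding integrated inequalities are continuous in the data and the source. We may thus assume that these involve finitely many $e_j$, with Hankel transforms in $C_c^\infty(0,\infty)$. Then $U_t=O(r)$ and $U_r,W_1=O(1)$, so there is no boundary term at $r=0$. Now take the source to be $-\abs u^4u$. Its contribution is computed by the divergence theorem, which applies because $\abs u^6\in W^{1,1}$ on compact subintervals of $t<0$.

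By \eqref{eq:monotone}, $E_0$ has a limit $E_*$ as $t\uparrow0$, and
\[
2\abs tE_*\le G(t)\le\abs t\Big(2E_0(t)-\int_0^{\abs t}W\,dr\Big).
\]
Hence $\int_{r<\abs t}\abs u^6\le12(E_0(t)-E_*)\to0$. By \eqref{eq:small} and \eqref{eq:holder}, $\one_{K_0}\abs u^4u\in L^1L^2$ for $t_1$ close to $0$.

On $K_0$ the solution thus agrees with a function whose Cauchy data are continuous in $\dom\times L^2$ up to $t=0$. The inequalities of Hardy and Sobolev then show that $E_*=0$. Choose $t_1$, and then $\delta>0$, so that $6E_\delta(t_1)\le\varepsilon^6$. Since $E_\delta$ is nonincreasing, \eqref{eq:small} applies to $K_\delta$. This region contains $(t_1,0)\times\{r<\delta\}$, so the solution continues past $t=0$. Time reversal completes the proof. \qed

\end{document}
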